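\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Syst}{Syst}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qab}{\Q^{\mathrm{ab}}}
\newcommand{\CH}{\mathcal{H}^n_{\C}}

\title{Systoles of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

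\begin{abstract}
We bound the systole of every finite volume complex hyperbolic $n$-manifold, $n\geq2$, from below in terms of the degree of its trace field over the maximal abelian subfield. No arithmeticity is assumed. It follows that the real hyperbolic spaces are the only irreducible symmetric spaces of non-compact type for which arbitrarily short systoles occur over fields of bounded degree, or over abelian fields. We also show that if the number of non-compact Galois conjugates is bounded, then a closed geodesic of length $\epsilon$ forces the volume to be doubly exponential in $\epsilon^{-1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\CH$ be complex hyperbolic $n$-space, with holomorphic sectional curvature $-1$. A \emph{complex hyperbolic $n$-manifold} will be a quotient $M=\Gamma\backslash\CH$ by a torsion-free lattice $\Gamma<\PU(n,1)$, so cusps are allowed. We write $\Syst(M)$ for the infimum of the lengths of the closed geodesics of $M$, and call
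\[
F=\Q(\tr\Ad\gamma:\gamma\in\Gamma)
\]
the \emph{trace field} of $M$. For $n\geq2$ it is a totally real number field.

Compact real hyperbolic manifolds with arbitrarily short systoles exist in all dimensions. This is classical in dimensions $2$ and $3$. It is due to Agol \cite{Agol} in dimension $4$, and to Belolipetsky and Thomson \cite{BT} and Bergeron, Haglund and Wise \cite{BHW} in general. These \emph{inbred} manifolds can all be taken to have trace field $\Q(\sqrt5)$, with a compact group at the second real place and with volume polynomial in the inverse of the systole (\cite[Proposition~4.2]{BT}, \cite{Thomson}).

At the end of their paper, Belolipetsky and Thomson ask about other symmetric spaces. They observe that the arithmeticity theorems and Lehmer's conjecture leave $\CH$ as the only candidate for a version of their result. Systole bounds for arithmetic manifolds can be found in \cite{GV,Kim,LLM}. The difficulty with $\CH$ is that it has non-arithmetic quotients, at least for $n=2,3$, and these are not classified.

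Our main result covers all quotients of $\CH$.

\begin{theorem}\label{thm:systole}
For every $n\geq2$ there is a constant $c_n>0$ with the following property. Let $M$ be a complex hyperbolic $n$-manifold with trace field $F$, and let $a=[F:F\cap\Qab]$ be the degree of $F$ over its maximal abelian subfield. Then
\[
\Syst(M)\geq\frac{c_n}{\sqrt a\,(\log 2a)^{14}}.
\]
\end{theorem}

In particular there is a uniform lower bound, independent of the degree, when $F$ lies in a cyclotomic field, as it does for the Deligne--Mostow lattices \cite{DM}. The theorem also shows that the phenomenon produced by inbreeding characterises real hyperbolic space. We define the trace field of a lattice in any simple Lie group by the formula above.

\begin{corollary}\label{cor:classification}
Let $X$ be an irreducible symmetric space of non-compact type, and consider its quotients by torsion-free lattices in $\Isom(X)^\circ$. The following are equivalent:
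\begin{enumerate}
\item $X$ is a real hyperbolic space;
\item there are quotients with arbitrarily short systoles and the same trace field;
\item there are quotients with arbitrarily short systoles whose trace fields have bounded degree over their maximal abelian subfields.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:systole} starts from the work of Bader, Fisher, Miller and Stover \cite{BFMS} and of Baldi and Ullmo \cite{BU}, by which $\Gamma$ is integral and its Galois conjugates underlie variations of Hodge structure. The Schwarz lemma then forces all conjugates of the eigenvalues of a short element to lie close to the unit circle. For Fuchsian groups with a modular embedding this use of the Schwarz lemma goes back to Schmutz Schaller and Wolfart \cite{SW}.

At this point Dimitrov's solution of the Schinzel--Zassenhaus problem \cite{Dimitrov} would give a bound of order $1/[F:\Q]$. The exponent $1/2$ comes from a further observation. In a unitary group a definite part of the Mahler measure is carried by \emph{positive real} eigenvalues, whereas the conjugates of a number of small height are nearly equidistributed on the circle.

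\medskip

Our second result concerns volume. Let $r$ be the number of embeddings $\sigma\colon F\to\R$ for which the corresponding Galois conjugate of $\Gamma$ is unbounded. Thus $r\geq1$, with equality exactly when $\Gamma$ is arithmetic.

\begin{theorem}\label{thm:volume}
For every $n\geq2$ there is a constant $b_n>0$ such that every complex hyperbolic $n$-manifold satisfies
\[
\Vol(M)\geq b_n\exp\left(\frac{b_n}{r}\,\exp\frac{b_n}{\bigl(r\Syst(M)\bigr)^{1/3}}\right).
\]
Moreover, if $\Syst(M_i)\to0$ and $\Vol(M_i)$ is bounded by a polynomial in $1/\Syst(M_i)$, then $r(M_i)\geq\Syst(M_i)^{-2+o(1)}$.
\end{theorem}

For comparison, the inbred real hyperbolic manifolds mentioned above have $r=1$ and polynomial volume. For arithmetic manifolds a bound of the kind in Theorem~\ref{thm:volume} follows from Prasad's volume formula \cite{GV}. No such formula is available in general. We use Breuillard's height gap theorem \cite{Breuillard} instead, following the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} and its extension to semi-arithmetic Fuchsian groups in \cite{BCDT}.

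Both theorems are unconditional, but they do not give a lower bound for the systole that depends on $n$ alone. That problem stays open, and we describe what is left of it in Sect.~\ref{sec:open}.

In Sect.~\ref{sec:2} we deduce Theorem~\ref{thm:systole} from a lemma on Galois conjugates, which is proved in Sect.~\ref{sec:3}. Theorem~\ref{thm:volume} is proved in Sect.~\ref{sec:4}. The last section contains the proof of Corollary~\ref{cor:classification} and some further consequences.

\section{Proof of Theorem \ref{thm:systole}}\label{sec:2}

Fix $n\geq2$ and a lattice $\Gamma<\PU(n,1)$ with trace field $F$. Put
\[
d=[F:\Q],\qquad N=\dim\PU(n,1)=n^2+2n,\qquad\kappa=N^{3/2}.
\]
By Vinberg \cite{Vinberg}, in a suitable basis the adjoint representation becomes a homomorphism $\rho\colon\Gamma\to\GL_N(F)$. Applying an embedding $\sigma\colon F\to\R$ to the entries gives a representation $\rho^\sigma$. For $\gamma\in\Gamma$ let $\ell(\gamma)$ be its translation length in $\CH$, and set
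\[
P_\gamma(t)=\prod_{\sigma}\det\bigl(t-\rho^\sigma(\gamma^2)\bigr).
\]
For a monic polynomial $P$ we define, counting roots with multiplicity,
\[
m(P)=\sum_{P(\beta)=0,\ |\beta|>1}\log|\beta|,
\qquad
m_+(P)=\sum_{P(\beta)=0,\ \beta\in(1,\infty)}\log\beta .
\]
Both quantities are additive over factors. If $\beta$ is an algebraic integer with minimal polynomial $Q$, its Weil height is $h(\beta)=m(Q)/\deg Q$.

The geometric input is the following lemma, whose proof we postpone.

\begin{lemma}\label{lem:conjugates}
\begin{enumerate}
\item[(a)] For each $x\in\CH$ there is a constant $A$, depending on $\Gamma$ and $x$, such that $\|\rho^\sigma(\gamma)\|\leq Ae^{\kappa\dist(x,\gamma x)}$ for all $\gamma\in\Gamma$ and all $\sigma$.
\item[(b)] The polynomial $P_\gamma$ lies in $\Z[t]$. Its roots have modulus at most $e^{2\kappa\ell(\gamma)}$, and at most $Nr$ of them have modulus greater than $1$.
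\item[(c)] If $\ell(\gamma)>0$, then $0<m(P_\gamma)\leq N\,m_+(P_\gamma)$.
\end{enumerate}
\end{lemma}

We also need to know that an algebraic integer of small height has few real conjugates near $1$. This is a standard kind of equidistribution estimate (cf.~\cite{Mignotte}), and we prove the form that we use.

\begin{lemma}\label{lem:real}
Let $Q\in\Z[t]$ be monic and irreducible of degree $D$. Put $h=m(Q)/D$ and $\lambda=(\log2D)/D$. If $\delta>0$ and $Q$ has $R$ roots in the interval $(1,e^\delta]$, then
\[
R/D\leq2\delta+9\sqrt{h+\lambda}.
\]
\end{lemma}

\begin{proof}
Let $\beta_1,\dots,\beta_D$ be the roots. Put $z_i=\beta_i$ if $|\beta_i|\leq1$, and $z_i=1/\bar\beta_i$ otherwise. Since $|z-w|\leq|1-z\bar w|$ on the closed unit disc, in every case
\[
|\beta_i-\beta_j|\leq\max(1,|\beta_i|)\,\max(1,|\beta_j|)\,|1-z_i\bar z_j|.
\]
The discriminant of $Q$ is a non-zero integer, so
\begin{equation}\label{eq:disc}
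-\sum_{i\neq j}\log|1-z_i\bar z_j|\leq2D\,m(Q).
\end{equation}

Let $u=e^{-1/D}$ and $s_k=\sum_iz_i^k$, and consider
\[
E=\sum_{k\geq1}\frac{u^k|s_k|^2}{k}=-\sum_{i,j}\log|1-uz_i\bar z_j|.
\]
For $|w|\leq1$ we have $|1-uw|^2-u|1-w|^2=(1-u)(1-u|w|^2)\geq0$. Hence each term with $i\neq j$ exceeds the corresponding term of \eqref{eq:disc} by at most $1/(2D)$. Each term with $i=j$ is at most $-\log(1-u)\leq\log2D$. Therefore
\begin{equation}\label{eq:energy}
E\leq2D\,m(Q)+D/2+D\log2D\leq2D^2(h+\lambda).
\end{equation}

Now let $\eta=\max(\delta,1/D)$ and $v=e^{-\eta}$. The real part of $(1+vz_i)/(1-vz_i)$ is positive for every $i$. If $\beta_i\in(1,e^\delta]$, then $z_i\in[e^{-\eta},1)$, and this real part is at least $(1-e^{-2\eta})^{-1}\geq1/(2\eta)$. Summing over $i$ and applying the Cauchy--Schwarz inequality, we get
\[
\frac{R}{2\eta}\leq D+2\sum_{k\geq1}v^k|s_k|
\leq D+2E^{1/2}\Bigl(\sum_{k\geq1}k\,(v^2/u)^k\Bigr)^{1/2}.
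\]
Here $v^2/u\leq e^{-\eta}$ and $\sum_k ke^{-k\eta}=(2\sinh(\eta/2))^{-2}\leq\eta^{-2}$. So $R\leq2\eta D+4E^{1/2}$, and \eqref{eq:energy} gives
\[
R/D\leq2\delta+2/D+4\sqrt2\,\sqrt{h+\lambda}.
\]
The lemma follows because $2/D\leq3\sqrt\lambda$.
\end{proof}

Finally, we recall the theorem of Amoroso and Zannier \cite[Theorem~1.1]{AZ}, in a slightly weakened form. There is an absolute constant $c>0$ such that every non-zero algebraic number $\beta$ which is not a root of unity satisfies
\begin{equation}\label{eq:AZ}
h(\beta)\geq\frac{c}{D'(\log2D')^{13}},\qquad\text{where }D'=[\Qab(\beta):\Qab].
\end{equation}

We can now prove the theorem. Let $\gamma\in\Gamma$ represent a closed geodesic of length $\ell>0$, and put $\delta=2\kappa\ell$. By Lemma~\ref{lem:conjugates}(c) and additivity, $P_\gamma$ has a monic irreducible factor $Q\in\Z[t]$ with
\begin{equation}\label{eq:factor}
0<m(Q)\leq N\,m_+(Q).
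\end{equation}
Let $\beta$ be a root of $Q$, and let $D$, $h$, $\lambda$ and $R$ be as in Lemma~\ref{lem:real}. By Lemma~\ref{lem:conjugates}(b), every real root of $Q$ greater than $1$ lies in $(1,e^\delta]$, so $m_+(Q)\leq R\delta$. Thus
\[
h\leq N\delta\,\frac RD\leq2N\delta^2+9N\delta\sqrt h+9N\delta\sqrt\lambda .
\]
One of the three terms on the right is at least $h/3$, whence
\begin{equation}\label{eq:delta}
\delta\geq\frac1{27N}\min\Bigl(\sqrt h,\ \frac{h}{\sqrt\lambda}\Bigr).
\end{equation}

The number $\beta$ has degree at most $N$ over $\sigma(F)$ for some $\sigma$. Since $\Qab/\Q$ is Galois, $[\sigma(F)\Qab:\Qab]=a$. Hence $D'\leq\min(D,Na)$. The sequence $(\log2j)/j$ is non-increasing for integers $j\geq1$, so $\lambda\leq(\log2D')/D'$. As $m(Q)>0$, the bound \eqref{eq:AZ} applies to $\beta$. Substituting in \eqref{eq:delta}, we find an absolute constant $c'>0$ with
\[
2\kappa\ell=\delta\geq\frac{c'}{N\sqrt{D'}\,(\log2D')^{14}}
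\geq\frac{c'}{N\sqrt{Na}\,(\log2Na)^{14}}.
\]
Since $N$ and $\kappa$ depend only on $n$, this proves Theorem~\ref{thm:systole}. \hfill\qed

\section{The lemma on Galois conjugates}\label{sec:3}

A \emph{polarised complex variation of Hodge structure} on a complex manifold consists of a smooth complex vector bundle $V=\bigoplus_pV^p$, a flat connection $\mathcal D$ and a parallel Hermitian form $S$, subject to two conditions. First, the $V^p$ are $S$-orthogonal and $(-1)^pS$ is positive definite on $V^p$. Secondly,
\[
\mathcal D=\theta+\nabla+\theta^*,
\]
where $\nabla$ is a connection preserving each $V^p$, the $(1,0)$-form $\theta$ maps $V^p$ to $V^{p-1}$, and the $(0,1)$-form $\theta^*$ maps $V^p$ to $V^{p+1}$. The forms $(-1)^pS|_{V^p}$ add up to the \emph{Hodge metric}. For this metric $\nabla$ is unitary and $\theta^*$ is the adjoint of $\theta$.

Let $\mathbf G$ be the Zariski closure of $\rho(\Gamma)$. It is an adjoint group over $F$. We use the following known facts, which rest on the infinitesimal rigidity of $\Gamma$ and on work of Simpson, Mochizuki and Esnault--Groechenig. This is where the assumption $n\geq2$ enters.

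\begin{theorem}[{\cite[Theorem~1.5]{BFMS}, \cite[Theorem~1.3.1 and \S4.2]{BU}}]\label{thm:known}
The field $F$ is totally real, and $\Gamma$ has a torsion-free subgroup $\Gamma'$ of finite index such that:
\begin{enumerate}
\item[(i)] $\rho(\Gamma')$ preserves an $\mathcal O_F$-lattice in $F^N$;
\item[(ii)] for every $\sigma$, the real algebraic group $\mathbf G^\sigma$ is the adjoint group of some $\SU(p,q)$ with $p+q=n+1$;
\item[(iii)] for every $\sigma$, the complexification of $\rho^\sigma|_{\Gamma'}$ is the monodromy of a polarised complex variation of Hodge structure on $\Gamma'\backslash\CH$.
\end{enumerate}
\end{theorem}

Statement (iii) is often formulated for the direct sum over all $\sigma$. It passes to the summands by \cite[Proposition~1.13]{Deligne}.

The next lemma is the distance decreasing property of period maps, due to Griffiths and Schmid \cite{GS}. We include the proof because it is essential for us that the constant depends only on the rank.

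\begin{lemma}\label{lem:schwarz}
Let $V$ be a polarised complex variation of Hodge structure of rank $N$ on $\CH$, and let $s$ be a flat section. Then, in the Hodge metric,
\[
|s(x)|\leq e^{\kappa\dist(x,y)}\,|s(y)|\qquad\text{for all }x,y\in\CH.
\]
\end{lemma}

\begin{proof}
The points $x$ and $y$ lie on a complex geodesic, which is a totally geodesic holomorphic disc of curvature $-1$. Restrict $V$ to this disc, choose a coordinate $z$, and write $\theta=B\,dz$. Flatness of $\mathcal D$ says that $B$ is a holomorphic section of $\operatorname{End}V$ and that $\nabla$ has curvature $-[B,B^*]\,dz\wedge d\bar z$. Put $|B|^2=\tr BB^*$. The usual curvature inequality for a holomorphic section gives, wherever $B\neq0$,
\begin{equation}\label{eq:bochner}
\partial_z\partial_{\bar z}\log|B|^2
\geq\frac{\tr\bigl([[B,B^*],B]\,B^*\bigr)}{|B|^2}
=\frac{|[B,B^*]|^2}{|B|^2}.
\end{equation}

Number the non-zero summands $V^p$ by $j=0,\dots,k$ in order of increasing $p$, and let $H$ act on the $j$th of them as the scalar $j-k/2$. Then $[H,B]=-B$. Also $|H|^2\leq N^3/4$, because $k<N$. Hence
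\[
|B|^2=-\tr\bigl([H,B]B^*\bigr)=-\tr\bigl(H[B,B^*]\bigr)\leq\tfrac12N^{3/2}\,|[B,B^*]|.
\]
So the right-hand side of \eqref{eq:bochner} is at least $4N^{-3}|B|^2$. This means that the pseudo-metric $8N^{-3}|B|^2|dz|^2$ has curvature at most $-1$ wherever it does not vanish. By the Ahlfors--Schwarz lemma it is bounded above by the hyperbolic metric. Thus $|\theta(\xi)|\leq(N^3/8)^{1/2}$ for every unit tangent vector $\xi$.

A flat section satisfies $\nabla_\xi s=-(\theta(\xi)+\theta(\xi)^*)s$. If $s\neq0$, the derivative of $\log|s|$ along $\xi$ is therefore at most $2|\theta(\xi)|\leq\kappa$ in absolute value. Integration along the geodesic from $y$ to $x$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conjugates}]
(a) Fix $\sigma$, lift the variation of Theorem~\ref{thm:known}(iii) to $\CH$, and identify its space of flat sections with $\C^N$. The Hodge metric gives norms $|\cdot|_y$ on $\C^N$, for $y\in\CH$, with $|\rho^\sigma(\gamma)s|_{\gamma y}=|s|_y$ for $\gamma\in\Gamma'$. By Lemma~\ref{lem:schwarz},
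\[
|\rho^\sigma(\gamma)s|_x\leq e^{\kappa\dist(x,\gamma x)}|\rho^\sigma(\gamma)s|_{\gamma x}
=e^{\kappa\dist(x,\gamma x)}|s|_x .
\]
This proves (a) for $\Gamma'$. Multiplying by finitely many coset representatives and changing the norm affects only the constant $A$.

(b) The polynomial $P_\gamma$ is the norm from $F[t]$ of a monic polynomial, so it lies in $\Q[t]$. Some positive power of $\gamma$ lies in $\Gamma'$, so by (i) its roots are algebraic integers. Hence $P_\gamma\in\Z[t]$.

Apply (a) to $\gamma^{2k}$, take $k$th roots and let $k\to\infty$. Since $\dist(x,\gamma^{2k}x)/k\to2\ell(\gamma)$, the spectral radius of $\rho^\sigma(\gamma^2)$ is at most $e^{2\kappa\ell(\gamma)}$. Note that neither $A$ nor the index of $\Gamma'$ appears in this bound. If $\rho^\sigma(\Gamma)$ is bounded, all eigenvalues of $\rho^\sigma(\gamma^2)$ have modulus $1$. This leaves at most $Nr$ roots.

(c) By (ii), $\rho^\sigma(\gamma)$ is induced by a linear map of $\C^{n+1}$ which multiplies a non-degenerate Hermitian form by a real scalar. The square of this scalar is positive, so $\rho^\sigma(\gamma^2)=\Ad g$ for some $g\in\mathrm U(p,q)$. The eigenvalues of $\Ad g$ are the ratios of eigenvalues of $g$, and the spectrum of $g$ is invariant under $\mu\mapsto1/\bar\mu$. If $\mu$ is an eigenvalue of $g$ of largest modulus, then $1/\bar\mu$ is one of smallest modulus. Hence the spectral radius of $\Ad g$ equals $|\mu|^2$, and this positive number is itself an eigenvalue of $\Ad g$.

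The characteristic polynomial $\chi$ of $\Ad g$ therefore satisfies
\[
m(\chi)\leq N\log|\mu|^2\leq N\,m_+(\chi).
\]
Summing over $\sigma$ gives $m(P_\gamma)\leq Nm_+(P_\gamma)$. For the identity embedding $|\mu|^2=e^{2\ell(\gamma)}$, so $m(P_\gamma)>0$ when $\ell(\gamma)>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:volume}}\label{sec:4}

For a finite set $T\subset\GL_N(F)$ put
\[
h(T)=\frac1d\sum_v[F_v:\Q_v]\,\log^+\max_{g\in T}\|g\|_v,
\qquad
\widehat h(T)=\lim_{k\to\infty}\frac{h(T^k)}k,
\]
where $v$ runs over the places of $F$ and $\|\cdot\|_v$ is the standard operator norm. Breuillard's height gap theorem \cite{Breuillard} provides a constant $\varepsilon=\varepsilon(N)>0$, independent of the number field, such that $T$ generates a virtually solvable group whenever $\widehat h(T)\leq\varepsilon$.

\begin{proposition}\label{prop:ball}
Every complex hyperbolic $n$-manifold, $n\geq2$, contains an embedded ball of radius $L/2$, where $L=\varepsilon d/(\kappa r)$.
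\end{proposition}

\begin{proof}
For $x\in\CH$ let $T_x=\{\gamma\in\Gamma:\dist(x,\gamma x)<L\}$, and let $\Gamma_x$ be the group that it generates. By Theorem~\ref{thm:known}(i), the entries of the matrices in $\rho(\Gamma)$ have a common denominator. So the total contribution of the finite places to $h(\rho(T_x)^k)$ is bounded as $k\to\infty$. The same holds for the $d-r$ real places at which $\Gamma$ is bounded. By Lemma~\ref{lem:conjugates}(a), each of the other $r$ places contributes at most $(k\kappa L+O(1))/d$. Hence
\[
\widehat h(\rho(T_x))\leq\kappa rL/d=\varepsilon,
\]
and $\Gamma_x$ is virtually solvable.

Suppose that $\Gamma_x\neq1$ for every $x$. A discrete, torsion-free, virtually solvable group of isometries of $\CH$ is elementary, and all of its non-trivial elements have the same fixed set at infinity, consisting of one or two points. Denote this set for $\Gamma_x$ by $\Phi(x)$. An element of $T_x$ also lies in $T_y$ for all $y$ near $x$. So $\Phi$ is locally constant, and hence constant. Since $\Phi(\gamma x)=\gamma\Phi(x)$, the lattice $\Gamma$ would preserve a set of one or two points at infinity, which is impossible. Thus $\Gamma_x=1$ for some $x$, and the open ball of radius $L/2$ about $x$ embeds in $M$.
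\end{proof}

In the rest of this section $c_1,c_2,\dots$ denote positive constants depending only on $n$. A ball of radius $L/2$ in $\CH$ has volume $\frac{(4\pi)^n}{n!}\sinh^{2n}(L/4)$. Since $d\geq r$, we have $L\geq\varepsilon/\kappa$, and so the proposition gives
\begin{equation}\label{eq:voldeg}
\Vol(M)\geq c_1\exp(c_2\,d/r).
\end{equation}

Let $\gamma\in\Gamma$ have translation length $\ell>0$. The polynomial $P_\gamma\in\Z[t]$ is monic of degree $Nd$ and has $m(P_\gamma)>0$. Dobrowolski's theorem \cite{Dobrowolski} implies that $m(P_\gamma)\geq c_3(\log2Nd)^{-3}$. On the other hand, Lemma~\ref{lem:conjugates}(b) gives
\begin{equation}\label{eq:mahler}
m(P_\gamma)\leq2N\kappa\,r\ell .
\end{equation}
It follows that
\[
d\geq\frac1{2N}\exp\bigl(c_4(r\ell)^{-1/3}\bigr).
\]
Substituting this in \eqref{eq:voldeg} proves the first assertion of the theorem.

For the second, write $\ell_i=\Syst(M_i)$, and let $a_i$, $d_i$ and $r_i$ be the invariants of $M_i$. Theorem~\ref{thm:systole} gives $d_i\geq a_i\geq\ell_i^{-2+o(1)}$. If the volumes are polynomially bounded in $1/\ell_i$, then \eqref{eq:voldeg} gives $d_i/r_i=O(\log(1/\ell_i))$. Hence $r_i\geq\ell_i^{-2+o(1)}$. \hfill\qed

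\section{Remarks}\label{sec:5}

\subsection{Other symmetric spaces}
We prove Corollary~\ref{cor:classification}. Suppose first that $X$ is real hyperbolic. The fundamental groups of the manifolds of \cite[Proposition~4.2]{BT} lie in the $\Q(\sqrt5)$-points of a fixed orthogonal group, and they have trace field $\Q(\sqrt5)$ \cite{Thomson}. After passing to orientation covers, they satisfy (2) and (3).

Suppose that $X$ is not real hyperbolic. Then all trace fields are number fields, so (2) implies (3), and it suffices to exclude (3). For $X=\CH$ with $n\geq2$ this is Theorem~\ref{thm:systole}.

In the remaining cases every lattice $\Gamma$ in $G=\Isom(X)^\circ$ is arithmetic \cite{Margulis,Corlette,GrS}. So there is a semisimple $\Q$-group $\mathbf H$ and a surjection $\mathbf H(\R)^\circ\to G$ with compact kernel, such that some positive power $\gamma^k$ of any $\gamma\in\Gamma$ lifts to $\mathbf H(\Z)$. The adjoint characteristic polynomial of the lift has integer coefficients. Its roots are the eigenvalues of $\Ad\gamma^k$ together with numbers of modulus $1$.

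Let $\gamma$ represent a closed geodesic of length $\ell$, and let $\beta$ be an eigenvalue of $\Ad\gamma$ of largest modulus. Then $1<|\beta|\leq e^{C\ell}$, with $C$ depending only on $X$. By the preceding paragraph, $\beta$ is an algebraic integer all of whose conjugates have modulus at most $|\beta|$. Hence $0<h(\beta)\leq C\ell$. By Newton's identities the characteristic polynomial of $\Ad\gamma$ has coefficients in the trace field, so $[\Qab(\beta):\Qab]\leq a\dim G$. Now \eqref{eq:AZ} bounds $\ell$ from below in terms of $a$ and $X$. \hfill\qed

\subsection{The set of lengths}
Douba and Huang \cite{DH} used inbreeding to show that the systoles of compact real hyperbolic $n$-manifolds are dense in $\R_{>0}$; see also \cite{HZ}. In the complex case, for given $n\geq2$, $d$ and $\ell_0$, only finitely many numbers $\ell\leq\ell_0$ are lengths of closed geodesics in complex hyperbolic $n$-manifolds with trace field of degree at most $d$. Indeed, $e^{2\ell}$ is a root of $P_\gamma$, and by Lemma~\ref{lem:conjugates}(b) this is an integer polynomial of bounded degree with bounded coefficients.

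\subsection{Galois trace fields}
If the Galois closure of $F$ is small, Theorem~\ref{thm:systole} can be improved by adapting an argument of Amoroso and Masser \cite{AM}.

\begin{proposition}
For $n\geq2$ and $\tau>0$ there is a constant $c(n,\tau)>0$ such that every complex hyperbolic $n$-manifold satisfies $\Syst(M)\geq c(n,\tau)\,g^{-\tau}$, where $g$ is the degree of the Galois closure of its trace field.
\end{proposition}

\begin{proof}
Take $Q$, $\beta$ and $D$ as in \eqref{eq:factor}. Since $h(\beta)\leq2\kappa\ell$, it is enough to bound $h(\beta)$ from below. Fix an integer $k\geq2/\tau$.

Suppose that $\beta$ has $k$ multiplicatively independent conjugates. They generate a field of degree $e\leq N^kg$. By the theorem of Amoroso and David \cite{AD}, the product of their heights is at least $c(k)e^{-1}(\log3e)^{-C(k)}$, for positive constants $c(k)$ and $C(k)$. Hence $h(\beta)\geq c(n,k)g^{-2/k}$, as required.

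Otherwise the conjugates of $\beta$ generate, modulo roots of unity, a free abelian group of rank $j<k$. The Galois group acts on it through a finite subgroup of $\GL_j(\Z)$, which has order at most $b=3^{k^2}$. So the conjugates fall into at most $b$ classes modulo roots of unity. These classes are permuted transitively and thus have equal size. The members of a class have the same modulus, and at most one of them is a positive real number. If $e^\omega>1$ is the largest modulus of a conjugate, then \eqref{eq:factor} gives
\[
D\omega/b\leq m(Q)\leq N\,m_+(Q)\leq Nb\,\omega.
\]
Thus $D\leq Nb^2$, and \eqref{eq:AZ} bounds $h(\beta)$ from below in terms of $n$ and $k$.
\end{proof}

\subsection{Lehmer's conjecture and the remaining case}\label{sec:open}
A lower bound for the systole that depends only on $n$ is not known even for arithmetic quotients of $\CH$, where it is a case of a conjecture of Margulis \cite[Ch.~IX, 4.21]{Margulis}. Lehmer's conjecture asserts that $m(P)$ is bounded away from $0$ over all monic $P\in\Z[t]$ with $m(P)>0$. If it holds, then \eqref{eq:mahler} gives
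\[
\Syst(M)\geq c(n)/r
\]
for all complex hyperbolic $n$-manifolds with $n\geq2$.

We have not been able to remove the factor $1/r$. What we obtain is that a sequence of such manifolds with systoles tending to $0$ would either disprove Lehmer's conjecture or contain non-arithmetic lattices with arbitrarily many non-compact Galois conjugates. In both cases the trace fields would have unbounded degree over their maximal abelian subfields.

\end{document}
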